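\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bu}{\mathbf u}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ent}{ent}

\begin{document}
\title{Time change for random walks in random scenery and rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $[S,S^{-1}]$ transformation, that is, simple random walk in the random scenery $S$, remembers its scenery even after an arbitrary time change.
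\begin{enumerate}
\item If $S$ has positive entropy, the Kakutani class of $[S,S^{-1}]$ determines the Kakutani class of $S$ up to inversion. Previously the entropy of $S$ was known to be determined by the isomorphism class of $[S,S^{-1}]$.
\item If $S$ is the time-one map of a unipotent flow on $G/\Gamma$ that is not loosely Kronecker, the Kakutani class of the K-automorphism $[S,S^{-1}]$ determines $G$, $\Gamma$ and the unipotent subgroup.
\end{enumerate}
The mechanism is that every Kakutani equivalence between such systems takes returns of the walk to returns of the walk, up to a tight error.
\end{abstract}
\maketitle

\section{Introduction}

Most unipotent flows remain rigid when their time parameter is forgotten. To state this we fix some terminology. Two ergodic probability preserving flows are \textbf{monotone} (or \textbf{Kakutani}) \textbf{equivalent} if some measure class preserving bijection maps orbits onto orbits and respects their order. The equivalence is \textbf{even} if it distorts long time intervals by a factor $1+o(1)$. A \textbf{Kakutani factor} of a flow is a factor of a flow equivalent to it. These notions apply to automorphisms through their suspensions with roof $1$. A flow equivalent to an irrational linear flow on $\mathbb T^2$ is \textbf{loosely Kronecker}. See \cite{ORW} for the general theory.

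By a \textbf{unipotent flow} we mean an ergodic action of a one-parameter unipotent group $u_t=\exp(t\bu)$ on $G/\Gamma$. Here $G$ is the identity component of a real semisimple linear algebraic group without compact factors, $\Gamma$ is a lattice, and $G$ acts faithfully on $G/\Gamma$. Such a flow is loosely Kronecker exactly when $\bu$ lies in an ideal isomorphic to $\mathfrak{sl}_2(\R)$ \cite{KVW}. Answering a question of Ratner, Lindenstrauss and Wei \cite[Thm.~1.2]{LW1}, \cite{LW2} proved the following. If two unipotent flows that are not loosely Kronecker are Kakutani equivalent, then there are an isomorphism $\phi:G_1\to G_2$ and $c\in G_2$ with $\phi(\Gamma_1)=\Gamma_2$ and $\phi(u^{(1)}_t)=cu^{(2)}_tc^{-1}$.

\medskip

A time change alters the speed at which an orbit is read, but not the order. In this paper we ask what survives when the orbit is read back and forth along a recurrent random walk, and time is then changed as well. Let $S$ be an ergodic automorphism of $(Y,\nu)$, called the \textbf{scenery}, and let $\sigma$ be the shift on $\{\pm1\}^\Z$ with the uniform product measure. The \textbf{$[S,S^{-1}]$ transformation} is
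\[
T_S(\omega,y)=(\sigma\omega,\,S^{\omega_0}y).
\]
Its entropy is $\log 2$ for every $S$, and it is a K-automorphism if $S$ is totally ergodic \cite{Me}. Changing the sign of $\omega$ shows that $T_S\cong T_{S^{-1}}$.

Some sceneries leave no trace: if $S$ is an irrational rotation then $T_S$ is Bernoulli \cite{AS}. In the other direction, Kalikow \cite{Ka} proved that $T_S$ is not loosely Bernoulli when $S$ is the $2$-shift. This was extended by Rudolph \cite{Ru} and by den Hollander and Steif \cite{dHS}. Telling the systems $T_S$ apart from one another proved harder. Scenery entropy was shown to be an invariant for the one-sided systems \cite{HHR,Ba}, then for isomorphisms that fix the walk \cite{Aa}, and finally, by Austin \cite{Au}, for all isomorphisms. (For deterministic walks see \cite{CV}.) This raises the question of which other features of $S$ are visible in $T_S$, and in particular whether its whole Kakutani class is; cf.\ \cite[\S10]{Au}. Our main theorem answers this for every scenery of positive entropy, even if only the Kakutani class of $T_S$ is given.

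\begin{Theorem}\label{thm:main}
Let $S$ and $S'$ be ergodic automorphisms. Suppose that $S'$ has positive entropy, or that some unipotent flow which is not loosely Kronecker is a Kakutani factor of $S'$.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item\label{A1} If $T_{S'}$ is a Kakutani factor of $T_S$, then $S'$ or $S'^{-1}$ is a Kakutani factor of $S$.
\item\label{A2} If $T_S$ and $T_{S'}$ are Kakutani equivalent, then $S$ is Kakutani equivalent to $S'$ or to $S'^{-1}$. If the first equivalence is even, for instance an isomorphism, then the second can be taken even.
\item\label{A3} If $T_{S'}$ is a factor of $T_S$, then $\ent(S')\le\ent(S)$.
\end{enumerate}
\end{Theorem}

Kalikow's theorem is the case of \ref{A1} in which $Y$ is a point, and \ref{A3} is Austin's theorem for simple random walk. We use neither result in the proof. There are uncountably many Kakutani classes of finite positive entropy \cite{ORW}, so \ref{A2} gives uncountably many inequivalent $T_S$ with the same scenery entropy.

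For unipotent sceneries we obtain a complete classification.

\begin{Theorem}\label{thm:unip}
For $i=1,2$, let $S_i$ be the time-one map of a unipotent flow $u^{(i)}_t$ on $G_i/\Gamma_i$, and assume that the second flow is not loosely Kronecker. Then the following are equivalent:
\begin{enumerate}[label=\textup{(B\arabic*)}]
\item\label{B1} $T_{S_1}$ and $T_{S_2}$ are Kakutani equivalent;
\item\label{B2} $T_{S_1}$ and $T_{S_2}$ are isomorphic;
\item\label{B3} there are an isomorphism $\phi:G_1\to G_2$, an element $c\in G_2$ and a sign such that $\phi(\Gamma_1)=\Gamma_2$ and $\phi(u^{(1)}_t)=cu^{(2)}_{\pm t}c^{-1}$.
\end{enumerate}
\end{Theorem}

So the rigidity found in \cite{LW1}, which is an input to our proof, persists in systems that have no nontrivial factor of zero entropy. For Ratner's example \cite{Ra} it reads as follows.

\begin{Corollary}
For an oriented hyperbolic surface $\Sigma$ of finite area, let $S_\Sigma$ be the time-one map of the Cartesian square of its horocycle flow. The K-automorphisms $T_{S_\Sigma}$ and $T_{S_{\Sigma'}}$ are Kakutani equivalent if and only if $\Sigma$ and $\Sigma'$ are isometric.
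\end{Corollary}

We treat only simple random walk, whereas \cite{Ru,Au} allow more general cocycles. We do not claim a converse to \ref{A2}, and we leave open whether it holds for all aperiodic sceneries of zero entropy.

\medskip

The proof rests on the Main Lemma in \S\ref{sec:main}: when the walk in $T_S$ returns to its starting site, the walk in $T_{S'}$ is usually close to its own starting site. To show this we compare points that have the same future, or the same past, as in Hopf's ergodicity argument. Their images have almost the same names, and we deduce that the image sceneries are related. That names in $T_S$ carry robust information on the scenery is Kalikow's idea, and playing the past against the future is central in \cite{Au}. In positive entropy (\S\ref{sec:pos}) we extract this information without any induction on scales, using a matching of visits taken from Liggett's extra head scheme \cite{Li,MR}. In the unipotent case (\S\ref{sec:unip}) we adapt the polynomial gap argument of \cite{Ra,KVW,LW2}. The Main Lemma yields an orbit map between the sceneries, and in \S\ref{sec:mono} the diffusive behaviour of both walks forces it to be essentially monotone.

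\section{Some preliminaries}

\subsection{Our setup}
We write $T=T_S$. It acts on $\Omega=\{\pm1\}^\Z\times Y$ with the product measure $P$, and $T',\Omega',P'$ denote the same objects for $S'$. For $z=(\omega,y)$, let $s_t=s_t(z)$, $t\in\Z$, be the walk with $s_0=0$ and $s_{t+1}-s_t=\omega_t$. Thus $T^tz=(\sigma^t\omega,S^{s_t}y)$. A map is \textbf{nonsingular} if preimages of null sets are null. We discard invariant null sets without comment.

Let $r_k(z)$, $k\in\Z$, be the zeros of the walk in increasing order, with $r_0=0$, and put $Rz=T^{r_1(z)}z$. The map $R$ fixes $y$ and shifts the independent excursions of the walk. Hence $R$ \emph{is ergodic on every fibre} $\{\pm1\}^\Z\times\{y\}$. It follows that $T$ is ergodic. It also follows that, almost surely, every cylinder event for $\sigma^t\omega$ occurs with its correct frequency among the visits to any given site.

\subsection{Points with a common future}
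Two points of $\Omega$ \textbf{share their future} if they have the same $y$ and the same $\omega_j$ for $j\ge0$. They \textbf{share their past} if they have the same $y$ and the same $\omega_j$ for $j<0$. Replacing $\omega_j$ by $-\omega_{-1-j}$ conjugates $T$ to $T^{-1}$ and exchanges these notions, so we give proofs only for the future.

\begin{Lemma}\label{lem:share}
Let $g$ be a measurable map from $\Omega$ to a separable metric space, and let $\delta,\epsilon>0$. There is an a.e.\ finite function $n_0(z)$ with the following property. If $z_1,z_2$ share their future and $n\ge n_0(z_1),n_0(z_2)$, then $d(g(T^jz_1),g(T^jz_2))\le\delta$ for all but $\epsilon n$ of the integers $j\in[0,n]$.
\end{Lemma}

\begin{proof}
Choose $L$ and a map $g_L$, depending only on $y$ and $(\omega_j)_{j\ge-L}$, such that $d(g,g_L)\le\delta/2$ off a set of measure less than $\epsilon/3$. For $j\ge L$ we have $g_L(T^jz_1)=g_L(T^jz_2)$. Apply the ergodic theorem to the exceptional set along both orbits.
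\end{proof}

\subsection{An injective way of moving to the right}

\begin{Lemma}\label{lem:theta}
For each $w\ge2$ there is a positive integer valued function $\tau_w$ of $\omega$ such that $s_{\tau_w}=w$, the map $t\mapsto t+\tau_w(\sigma^t\omega)$ is almost surely injective on $\Z$, and
\[
\int\tau_w^{1/20}<\infty,\qquad \int\log(2+\tau_w)=O(\log w).
\]
\end{Lemma}

\begin{proof}
Let $\tau$ be the first $t>0$ such that the walk visits the sites $0$ and $1$ equally often during $[0,t]$. Then $s_\tau=1$. Suppose two times $t<t'$ had the same image under $t\mapsto t+\tau(\sigma^t\omega)$. Then the two counts started at $t$ would already balance before $t'$, which is impossible. So this map is injective, and hence $\theta\omega=\sigma^{\tau(\omega)}\omega$ preserves the measure.

The successive visits to $\{0,1\}$ form a fair coin sequence. The probability that more than $n$ of them are needed for the counts to balance is $O(n^{-1/2})$. A gap between two such visits exceeds $n^4$ with probability $O(n^{-2})$. So $P(\tau>n^5)=O(n^{-1/2})$, and $\tau^{1/20}$ is integrable. Put $\tau_w=\sum_{i<w}\tau\circ\theta^i$. Then $\int\tau_w^{1/20}=O(w)$, and the last estimate follows from Jensen's inequality.
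\end{proof}

\section{Reduction to a monotone map}

\begin{Definition}
Let $T,T'$ be ergodic automorphisms. A \textbf{monotone map} from $T$ to $T'$ is a nonsingular map $\Psi$, together with an integer valued cocycle $h$ and an integer $M$, such that
\begin{equation}\label{eq:mono}
\Psi(T^tz)=T'^{\,h(z,t)}\Psi(z),\qquad 0\le h(z,1)\le M,\qquad h(z,M)\ge1 .
\end{equation}
Its \textbf{speed} is the positive number $\bar h=\int h(z,1)$.
\end{Definition}

\begin{Lemma}\label{lem:red}
If $T'$ is a Kakutani factor of $T$, there is a monotone map from $T$ to $T'$. If $T$ and $T'$ are Kakutani equivalent, there are monotone maps in both directions that induce mutually inverse maps on orbits. These have speed $1$ when the equivalence is even.

If a flow $u_t$ on $X$ is a Kakutani factor of $S'$, there are a map $\pi:Y'\to X$ and a real cocycle $\rho$ with
\[
\pi(S'^{\,v}y)=u_{\rho(y,v)}\pi(y),\qquad 1/M\le\rho(y,1)\le M ,
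\]
such that preimages of flow-invariant null sets under $\pi$ are null.
\end{Lemma}

\begin{proof}
An equivalence becomes even after a constant rescaling of time. By \cite[Lemma~3.3]{LW1}, an even equivalence of ergodic flows can be modified by a measurable shift along orbits so that its time change function is uniformly as close to $1$ as we wish. So we may assume that the equivalence is uniformly bi-Lipschitz on orbits. Compose it with the factor map and restrict to the base of the suspension. This gives $\pi$. When the target is a suspension, project to its base to obtain $\Psi$.
\end{proof}

\section{Main lemma}\label{sec:main}

In \S\S\ref{sec:main}--\ref{sec:mono} the scenery $S'$ is as in Theorem~\ref{thm:main}, so it is aperiodic, and $\Psi$ is a monotone map from $T_S$ to $T_{S'}$. We write $\Psi(z)=(\omega'(z),y'(z))$, and $s'_t(z)$ for the walk with steps $\omega'(z)$. By nonsingularity, any almost sure property of $(\omega',y')$ holds for a.e.\ $z$. Let
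\[
a_k(z)=s'_{h(z,r_k(z))}(z)
\]
be the position of the image walk at the $k$-th return of the original walk. Then $y'(R^kz)=S'^{\,a_k(z)}y'(z)$.

\begin{Lemma}[Main Lemma]\label{lem:main}
There are a set $\cK\subset\Omega$ of positive measure and a constant $a_*$ such that $|a_k(z)|\le a_*$ whenever $z\in\cK$ and $R^kz\in\cK$.
\end{Lemma}

We prove it in \S\ref{sec:pos} and \S\ref{sec:unip}. It is used through the following consequence.

\begin{Proposition}\label{prop:psi}
There are measurable maps $\psi:Y\to Y'$ and $b:\Omega\to\Z$ such that $y'(z)=S'^{\,b(z)}\psi(y)$ for a.e.\ $z=(\omega,y)$. Moreover, there is a cocycle $F$ with $\psi(S^vy)=S'^{\,F(y,v)}\psi(y)$, and
\begin{equation}\label{eq:walks}
s'_{h(z,t)}(z)=F(y,s_t(z))+b(T^tz)-b(z).
\end{equation}
\end{Proposition}

\begin{proof}
Let $Y_0$ be the set of $y$ whose fibre meets $\cK$ in positive measure. For a.e.\ $z$ over $Y_0$, the set $\{a_k(z):R^kz\in\cK\}$ is nonempty and bounded. Let $-b(z)$ be its minimum. The point $S'^{-b(z)}y'(z)$ is $R$-invariant, so it is a function $\psi(y)$ of $y$ alone. For $y\notin Y_0$, choose $v$ measurably with $S^vy\in Y_0$ and put $\psi(y)=\psi(S^vy)$.

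The walk visits every site, and $y'(T^tz)$ lies in the orbit of $y'(z)$. So $y'(z)$ and all the points $\psi(S^vy)$ lie in the orbit of $\psi(y)$. This defines $b$ and $F$. Computing $y'(T^tz)$ in two ways gives \eqref{eq:walks}.
\end{proof}

\section{Sceneries of positive entropy}\label{sec:pos}

Assume $\ent(S')>0$. By Sinai's factor theorem there is a nonconstant $f:Y'\to\{0,1\}$ such that the functions $f\circ S'^{\,v}$ are independent. We call $c_z(v)=f(S'^{\,v}y'(z))$ the \textbf{colour} of the site $v$.

\subsection{Regular scales}
An integer $m$ is \textbf{$\Lambda$-regular} for $z$ if the following two conditions hold:
\begin{itemize}
\item the walk $s'(z)$ visits every site of $[-m,m]$ at least $m$ times during $[0,\Lambda m^2]$, and also during $[-\Lambda m^2,0]$;
\item $|s'_t(z)|\le\Lambda m/2$ for $|t|\le\Lambda^{3/2}m^2$.
\end{itemize}

\begin{Lemma}\label{lem:reg}
If $\Lambda$ is large, then for a.e.\ $z$ the set of $k$ such that $2^k$ is not $\Lambda$-regular has upper density less than $1/100$.
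\end{Lemma}

\begin{proof}
Simple random walk can be coupled with Brownian motion so that, almost surely, the positions at time $n$ differ by $O(n^{1/3})$, and so do the local times, uniformly in the site \cite[Ch.~10]{Re}. Consider the event that the Brownian local time at time $\Lambda$ exceeds $2$ throughout $[-1,1]$ and that $|W_t|<\Lambda/3$ for $t\le\Lambda^{3/2}$. Its probability tends to $1$ as $\Lambda\to\infty$. Apply the ergodic theorem to this event and the ergodic map $W_t\mapsto W_{4t}/2$, in each of the two time directions.
\end{proof}

Fix such a $\Lambda\ge9M^4$ which is a power of $2$. From now on ``regular'' means $\Lambda$-regular.

\subsection{Copying one scenery from another}

\begin{Lemma}\label{lem:copy}
For every $\eta>0$ there are sets $\mathcal A_m$ with $|\mathcal A_m|\le2^{\eta m}$, maps
\[
D_m:\{0,1\}^{[-\Lambda m,\Lambda m]}\times\mathcal A_m\to\{0,1\}^{[-m,m]},
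\]
and an a.e.\ finite function $m_0(z)$, with the following property. Suppose that $z_1,z_2$ share their future or their past, that $m\ge m_0(z_1),m_0(z_2)$, and that $m$ is regular for both points. Then
\[
c_{z_1}|_{[-m,m]}=D_m\big(c_{z_2}|_{[-\Lambda m,\Lambda m]},\,\alpha\big)\qquad\text{for some }\alpha\in\mathcal A_m .
\]
\end{Lemma}

\begin{proof}
We describe the first word, given the second, with fewer than $\eta m-1$ bits. Let $w$ be large and $\epsilon$ small, to be chosen, and let $n=\Lambda m^2$. The constants $M_1,M_2,M_3$ below depend only on $M$. Write $s,\tilde s$ for the walks $s'(z_1),s'(z_2)$, and suppose that $z_1,z_2$ share their future.

\smallskip
\emph{Step 1: corresponding sites.} For $t\ge0$, let $j(t)$ be the largest $j$ with $h(z_1,j)\le t$, and put
\[
p(t)=\tilde s_{h(z_2,j(t))}+s_t-s_{h(z_1,j(t))}.
\]
By \eqref{eq:mono} we have $0\le t-h(z_1,j(t))<M$ and $j(t)\le M(t+1)$, and also
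\[
|p(t')-p(t)|\le M_1|t'-t|.
\]
Regularity for $z_2$ gives $|p(t)|+w\le\Lambda m$ for $t\le2n$, once $m$ is large. Call $t$ \emph{bad} unless
\[
c_{z_1}(s_t+i)=c_{z_2}(p(t)+i)\qquad\text{for }0\le i<w .
\]
If $t$ is bad, the map $z\mapsto c_z|_{[-M,M+w]}$ takes different values at $T^{j(t)}z_1$ and $T^{j(t)}z_2$. So by Lemma~\ref{lem:share}, at most $\epsilon n$ times in $[0,2n]$ are bad when $m$ is large.

\smallskip
\emph{Step 2: chains.} Put $\tau(t)=\tau_w(\sigma^t\omega'(z_1))$ and $J=\lceil\log m\rceil$. The \emph{chain} starting at $t_0$ is given by $t_{i+1}=t_i+\tau(t_i)$. It satisfies $s_{t_i}=s_{t_0}+iw$. Hence the colours $c_{z_1}$ on $[s_{t_0},s_{t_0}+Jw)$ can be recovered from $c_{z_2}$ and the following data: the number $p(t_0)$, the increments $p(t_{i+1})-p(t_i)$, a flag for each $t_i$ saying whether it is bad, and $w$ colours for each bad $t_i$. With a self-delimiting code for the increments, the data other than $p(t_0)$ take at most $\sum_{i<J}\kappa(t_i)$ bits, where
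\[
\kappa(t)=M_2\log(2+\tau(t))+w\cdot1_{\{t\text{ bad}\}}.
\]
Call $t_0\in[0,n]$ \emph{usable} if $\tau(t_i)\le m$ for all $i<J$, so that the chain stays in $[0,2n]$, and if $\sum_{i<J}\kappa(t_i)\le\eta Jw/10$.

By Lemma~\ref{lem:theta} and the ergodic theorem, for large $m$,
\[
\#\{0\le t\le2n:\tau(t)>m\}=O(nm^{-1/20}),\qquad \sum_{t=0}^{2n}\kappa(t)\le n(M_3\log w+\epsilon w).
\]
For each $i$ the map $t_0\mapsto t_i$ is injective. So only $O(Jnm^{-1/20})=o(n)$ values of $t_0$ violate the first condition. Summed over the remaining $t_0$, the quantity $\sum_{i<J}\kappa(t_i)$ is at most $Jn(M_3\log w+\epsilon w)$. By Markov's inequality, the number of unusable times is at most
\[
o(n)+\frac{10n}{\eta}\Big(\frac{M_3\log w}{w}+\epsilon\Big).
\]
We choose $w$ and $\epsilon$ so that this is less than $\eta m^2/10$ for large $m$. Since $m$ is regular for $z_1$, all but $\eta m/10$ sites of $[-m,m]$ are visited at a usable time.

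\smallskip
\emph{Step 3: the description.} Scan $[-m,m]$ from left to right. If the current site is visited at a usable time, describe the next $Jw$ colours by the chain starting at that time. Otherwise write down its colour and move on by one site. One extra bit records which case occurs. The total length is at most
\[
\Big(\frac{2m+1}{Jw}+1\Big)\Big(2+\log_2(2\Lambda m+1)+\frac{\eta Jw}{10}\Big)+\frac{2\eta m}{10}
=\Big(\frac{4\eta}{10}+O\Big(\frac1w\Big)+o(1)\Big)m .
\]
This is less than $\eta m-1$ if $w$ and $m$ are large. The rule $D_m$ that rebuilds the word depends only on $m$, $w$ and $\Lambda$, and it is the same for points that share their past.
\end{proof}

\subsection{Proof of the Main Lemma in positive entropy}
Let $q<1$ be the larger of the probabilities of the two colours. Choose $\eta$ with $2^{3\Lambda^2\eta}q^2<1$. By composing $D_{\Lambda^2m}$, $D_{\Lambda m}$ and $D_m$, each word on $[-\Lambda^3m,\Lambda^3m]$ produces a list of at most $2^{3\Lambda^2\eta m}$ words on $[-m,m]$.

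Say that a colouring $c$ has a \emph{repetition at scale $m$} if, for some $a$ with $2\Lambda^3m<|a|\le m^3$, the word $c(a+\cdot)|_{[-m,m]}$ is in the list produced by $c|_{[-\Lambda^3m,\Lambda^3m]}$. The two windows are disjoint, so for independent colours this has probability at most $2m^3\,2^{3\Lambda^2\eta m}q^{2m}$. Hence for a.e.\ $z$, the colouring $c_z$ has repetitions at only finitely many scales.

Choose $l_0$ so that $P(\cK_0)>0.9$, where $\cK_0$ is the set of $z$ such that:
\begin{itemize}
\item $m_0(z)\le2^{l_0}$, and $c_z$ has no repetition at any scale $m\ge2^{l_0}$;
\item for every $l_1\ge l_0$, the number $2^l$ is regular for all but $l_1/100$ of the $l\in[1,l_1]$.
\end{itemize}
Let $\cK$ be the set of $z\in\cK_0$ at which $P(\cK_0\mid y,(\omega_j)_{j<0})>1/2$. Then $P(\cK)\ge0.7$.

Suppose that $z$ and $\tilde z=R^kz$ lie in $\cK$, and put $a=a_k(z)$, so that $c_{\tilde z}=c_z(a+\cdot)$. The two points have the same $y$. By the definition of $\cK$, a single future completes both of their pasts to points of $\cK_0$. So there are $z_1,z_2\in\cK_0$ such that $z,z_1$ share their past, $z_1,z_2$ share their future, and $z_2,\tilde z$ share their past.

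Assume that $|a|$ is large, and define $l_1$ by $4\Lambda^32^{l_1}\le|a|<8\Lambda^32^{l_1}$. Since $12(l_1+2\log_2\Lambda)/100<l_1/2$, there is $l\in[l_1/2,l_1]$ such that, with $m=2^l$, the numbers $m,\Lambda m,\Lambda^2m$ are regular for all four points. We have $2\Lambda^3m<|a|\le m^3$. Three applications of Lemma~\ref{lem:copy} show that $c_{\tilde z}|_{[-m,m]}$ is in the list produced by $c_z|_{[-\Lambda^3m,\Lambda^3m]}$. Thus $c_z$ has a repetition at scale $m$, contradicting $z\in\cK_0$. So $|a|$ is bounded by a constant. \qed

\section{Unipotent sceneries}\label{sec:unip}

Let $U=\{u_t\}$ define a unipotent flow on $X=G/\Gamma$ that is not loosely Kronecker, and let $N$ be the normalizer of $U$. Complete $\bu$ to an $\mathfrak{sl}_2$-triple. Its span $\mathfrak h$ is not an ideal of $\mathfrak g$. Let $H$ be the corresponding image of $\SL_2(\R)$, and let $d_r\in H$ be the diagonal element with $d_ru_td_r^{-1}=u_{rt}$.

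Write $\mathfrak g=\mathfrak h\oplus\mathfrak z\oplus\mathfrak r$, where $\mathfrak z$ is the centralizer of $\mathfrak h$ and $\mathfrak r$ is the sum of nontrivial irreducible $H$-modules. Let $\mathbf p\in\bigwedge^3\mathfrak g$ span $\bigwedge^3\mathfrak h$. This vector is fixed by $H$ and by the centralizer of $H$. The normalizer of $\mathfrak h$ in $\mathfrak g$ is $\mathfrak h\oplus\mathfrak z$, so $\mathbf x\mapsto\mathbf x\cdot\mathbf p$ is injective on $\mathfrak r$. We write $\|g\|$ for the larger of the operator norms of the matrices $g$ and $g^{-1}$, and $B_\delta$ for the $\delta$-ball about the identity in $G$.

\subsection{A Diophantine condition}
Given $D$, a point $x\in X$ is \textbf{$Q$-Diophantine} if $|\gamma\mathbf p-\mathbf p|\ge Q^{-D}$ for every $\gamma\ne e$ in the stabilizer of $x$ with $\|\gamma\|\le Q$.

\begin{Lemma}\label{lem:dio}
There are $D,c>0$ such that the set of points that are not $Q$-Diophantine has measure $O(Q^{-c})$. Moreover, a.e.\ point has trivial stabilizer in $N$.
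\end{Lemma}

\begin{proof}
In this proof $C$ denotes constants independent of $D$. Let $\mathfrak g_u$ be the sum of the simple ideals in which $\bu$ has a nonzero component. We claim that
\begin{equation}\label{eq:liou}
\|(\Ad\gamma-1)|_{\mathfrak g_u}\|\gg\|\gamma\|^{-C}\qquad(e\ne\gamma\in\Gamma).
\end{equation}
Since $G$ acts faithfully, $\gamma$ is not central. So $\Ad\gamma$ is nontrivial in some irreducible factor of the lattice, and by ergodicity this factor contains a simple ideal of $\mathfrak g_u$. If the factor is simple, \eqref{eq:liou} follows from discreteness. Otherwise the factor is arithmetic \cite[Ch.~IX]{Ma}. By irreducibility $\Ad\gamma$ is nontrivial on that simple ideal. In a suitable basis its entries there are algebraic numbers of bounded degree and denominator, with conjugates of size $O(\|\gamma\|^C)$. Liouville's inequality then gives \eqref{eq:liou}.

Let $V$ be the span of $G\mathbf p$. A simple ideal of $\mathfrak g_u$ that kills $\mathbf p$ would normalize $\mathfrak h$, and hence would equal $\mathfrak h$. So $V$ is a faithful representation of the adjoint group of $\mathfrak g_u$, and \eqref{eq:liou} gives $\|(\gamma-1)|_V\|\gg\|\gamma\|^{-C}$.

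Outside a set of measure $O(Q^{-c})$, every point is of the form $g\Gamma$ with $\|g\|\le Q$ \cite[\S5]{KM2}. If such a point is not $Q$-Diophantine, then $|(\gamma-1)g^{-1}\mathbf p|\le Q^{C-D}$ for one of the $O(Q^C)$ elements $e\ne\gamma\in\Gamma$ with $\|\gamma\|\le Q^3$. Cover $\{\|g\|\le Q\}$ by $O(Q^C)$ translates $Bg_0$ of a fixed small ball $B$. The analytic map $g\mapsto g^{-1}\mathbf p$ on $B$ spans $V$. So by \cite[Prop.~3.4]{KM1} there is $c'>0$ such that, for every nonzero linear map $L$ on $V$, the set $\{g\in B:|Lg^{-1}\mathbf p|\le\delta\|L\|\}$ has measure $O(\delta^{c'})$. Apply this to $L=(\gamma-1)g_0^{-1}|_V$, which has norm $\gg Q^{-C}$. The total measure is $O(Q^{C-c'D})$, and we take $D$ large.

Finally, suppose that $\gamma\in\Gamma$ and $g\gamma g^{-1}\in N$ for a set of $g$ of positive measure. By analyticity this holds for all $g$, so $\gamma$ lies in a normal subgroup of $G$ contained in $N$. Such a subgroup acts trivially on $\mathfrak g_u$, and \eqref{eq:liou} gives $\gamma=e$.
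\end{proof}

We say that $x$ is \textbf{Diophantine beyond $r_0$} if $d_r^{-1}x$ is $r^{1/(4D)}$-Diophantine for all $r\ge r_0$ of the form $2^{l/2}$, $l\in\N$. By the Borel--Cantelli lemma, a.e.\ $x$ has this property for some $r_0$.

\subsection{Matched sequences on two orbits}
Consider sequences $x_j=u_{\xi_j}x$ and $\tilde x_j=u_{\tilde\xi_j}\tilde x$, for $j\ge0$. Suppose that for certain $j$ we are given $g_j\in G$ with $\tilde x_j=g_jx_j$. We call $j$ and $j'$ \textbf{linked} if
\[
u_{-\tilde\xi_j}\,g_j\,u_{\xi_j}=u_{-\tilde\xi_{j'}}\,g_{j'}\,u_{\xi_{j'}}.
\]
This is an equivalence relation. The next lemma will be used with $\alpha=1/2$ here and with $\alpha=1$ in \S\ref{sec:timeone}.

\begin{Lemma}\label{lem:match}
Let $\alpha\in\{1/2,1\}$, and let $K$ be a compact group commuting with $H$. There are $\epsilon,\delta>0$ such that the following holds for every sufficiently large power of two $n_0$. Let $E\subset\N$ have lower density greater than $3/4$, and suppose that $\tilde x_j=g_jx_j$ with $g_j\in B_\delta K$ for $j\in E$. Assume that for all $j\in E$:
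\begin{enumerate}[label=\textup{(\alph*)}]
\item $j$ is linked to every $j'\in E$ with $|j'-j|<n_0$;
\item for $n\ge n_0$ and $j'\in E$ with $|j'-j|\le n$, we have $|\xi_{j'}-\xi_j|\le n^{\alpha+\epsilon}$ and $|\tilde\xi_{j'}-\tilde\xi_j|\le n^{\alpha+\epsilon}$, and no unit interval contains $\tilde\xi_{j'}$ for more than $n^{1-\alpha+\epsilon}$ of these $j'$;
\item $x_j$ is Diophantine beyond $n_0^{1/2}$.
\end{enumerate}
Then $\tilde x\in Nx$.
\end{Lemma}

\begin{proof}
Implied constants do not depend on $\epsilon$, $\delta$ or $n$. For $j\in E$ write
\[
g_j=\exp(\mathbf x_j)\,h_j\,z_j ,
\]
where $\mathbf x_j\in\mathfrak r$ and $h_j\in H$ are of size $O(\delta)$, and $z_j$ lies in a fixed compact subset of the centralizer of $H$. Let $c_j$ be the lower left entry of $h_j$, viewed as a matrix near the identity in $\SL_2(\R)$. An \emph{$n$-core} is a set of at least $n^{1-\epsilon}$ mutually linked elements of $E$ lying in an interval of length $n$.

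\smallskip
\emph{Step 1.} We claim that if $j$ belongs to an $n$-core, $n\ge n_0$, then
\begin{equation}\label{eq:kak}
|\Ad(u_t)\mathbf x_j|\le1\quad\text{for }|t|\le n^{\alpha-O(\epsilon)},\qquad |c_j|\le n^{-\alpha+O(\epsilon)}.
\end{equation}
That is, $g_j$ essentially lies in a Kakutani--Bowen ball in the sense of \cite{LW1}.

The function $\varphi(t)=u_tg_j\mathbf p-\mathbf p$ is a polynomial whose degree is bounded by a constant $d$. For $j'$ in the core we have $\varphi(\tilde\xi_{j'}-\tilde\xi_j)=g_{j'}\mathbf p-\mathbf p=O(\delta)$. By (b), the numbers $\tilde\xi_{j'}-\tilde\xi_j$ lie in $I=[-n^{\alpha+\epsilon},n^{\alpha+\epsilon}]$ and meet at least $n^{\alpha-2\epsilon}$ unit intervals. So $d+1$ of them are $n^{\alpha-3\epsilon}$-separated. Lagrange interpolation gives $\varphi=O(\delta n^{4d\epsilon})$ on $I$, and hence $\varphi'=O(\delta n^{4d\epsilon}/|I|)$ there. Since $\varphi(0)=O(\delta)$, we get $\varphi=O(\delta)$ on $n^{-4d\epsilon}I$.

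Now $\varphi(t)=\exp(\Ad(u_t)\mathbf x_j)\mathbf p-\mathbf p$, and $|\exp(\mathbf x)\mathbf p-\mathbf p|\gg|\mathbf x|$ for $\mathbf x$ in a fixed neighbourhood of $0$ in $\mathfrak r$. If $\delta$ is small, continuity in $t$ gives the first bound in \eqref{eq:kak}.

It follows that the matrix polynomials $u_t\exp(\pm\mathbf x_j)u_{-t}$ are of size at most $n^{O(\epsilon)}$ on $I$. Choose $j'$ in the core such that $\tilde v=\tilde\xi_{j'}-\tilde\xi_j$ satisfies $|\tilde v|\ge n^{\alpha-4\epsilon}$, and put $v=\xi_{j'}-\xi_j$. Since $j$ and $j'$ are linked,
\[
g_{j'}=\big(u_{\tilde v}\exp(\mathbf x_j)u_{-\tilde v}\big)\big(u_{\tilde v}h_ju_{-v}\big)z_j .
\]
So $\|u_{\tilde v}h_ju_{-v}\|\le n^{O(\epsilon)}$. The upper left entry of this element in $\SL_2(\R)$ is $\tilde vc_j+O(1)$. This gives the second bound in \eqref{eq:kak}.

\smallskip
\emph{Step 2.} Let $n\ge n_0$ be a power of two. We claim that two $n$-cores lying in an interval of length $2n^{1+\epsilon}$ are linked to each other.

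Put $r=n^\alpha$ and $\hat g=d_r^{-1}gd_r$, and let $j$ belong to an $n$-core. By \eqref{eq:kak} we have $\|\hat h_j\|\le n^{O(\epsilon)}$. Let $\hat{\mathbf x}=\Ad(d_r^{-1})\mathbf x_j$, so that $\Ad(u_t)\hat{\mathbf x}=\Ad(d_r^{-1})\Ad(u_{rt})\mathbf x_j$. In each irreducible summand of $\mathfrak r$, the map $\Ad(d_r^{-1})$ contracts the highest weight coordinate by a factor at least $r^{1/2}$. So this coordinate of $\Ad(u_t)\hat{\mathbf x}$ is at most $n^{-\alpha/2+O(\epsilon)}$ for $|t|\le1$. It is a polynomial in $t$ whose coefficients are, up to nonzero constants, the coordinates of $\hat{\mathbf x}$ in that summand. Therefore $|\hat{\mathbf x}|\le n^{-\alpha/2+O(\epsilon)}$, and
\begin{equation}\label{eq:renorm}
\|\hat g_j\|\le n^{O(\epsilon)},\qquad |\hat g_j\mathbf p-\mathbf p|\le n^{-\alpha/2+O(\epsilon)}.
\end{equation}

Take $j$ in the first core and $j'$ in the second, and define $v,\tilde v$ as in Step 1. The element $\gamma=u_{-v}g_{j'}^{-1}u_{\tilde v}g_j$ fixes $x_j$. So
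\[
\hat\gamma=u_{-v/r}\,\hat g_{j'}^{-1}\,u_{\tilde v/r}\,\hat g_j
\]
fixes $d_r^{-1}x_j$. By (b) we have $|v|/r,|\tilde v|/r\le n^{O(\epsilon)}$, so $\hat\gamma$ also satisfies the bounds \eqref{eq:renorm}. If $\epsilon$ is small, then $\|\hat\gamma\|\le r^{1/(4D)}$ and $|\hat\gamma\mathbf p-\mathbf p|<r^{-1/4}$. By (c), $\gamma=e$. This says that $j$ and $j'$ are linked.

\smallskip
\emph{Step 3.} Let $n_{k+1}$ be the least power of two that is at least $n_k^{1+\epsilon}$. Put $\theta_0=1/4$ and $\theta_{k+1}=\theta_k+2^{-k-2}$, so that $\theta_k<3/4$. A block $[in_k,(i+1)n_k)$ is \emph{dense} if $E$ has density at least $\theta_k$ in it. We assign an $n_k$-core to each dense block of level $k$.

For $k=0$ we take all the elements of $E$ in the block, using (a). In a dense block of level $k+1$, a proportion at least $2^{-k-2}$ of the blocks of level $k$ are dense. We take the union of their cores. Its elements are mutually linked by Step 2. If $n_0$ is large, their number is at least
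\[
2^{-k-2}\,\frac{n_{k+1}}{n_k}\,n_k^{1-\epsilon}\ge n_{k+1}^{1-\epsilon}.
\]

The block $[0,n_k)$ is dense for all large $k$, and the cores of these blocks increase. So some $j$ satisfies \eqref{eq:kak} for arbitrarily large $n$. Then $\mathbf x_j$ is fixed by $\Ad U$ and $c_j=0$. Hence $g_j\in N$, and so $\tilde x\in Nx$.
\end{proof}

\begin{Remark}\label{rem:link}
Condition (a) is arranged as follows. After $n_0$, fix a compact set $X_0\subset X$ and then a small $\delta_0<\delta$. Suppose that $x_i,x_{i+1}\in X_0$ and $g_i,g_{i+1}\in B_{\delta_0}$. Suppose also that the increments $v=\xi_{i+1}-\xi_i$ and $\tilde v=\tilde\xi_{i+1}-\tilde\xi_i$ are bounded by a fixed constant and differ by at most $\delta_0$. Then $g_{i+1}$ and $u_{\tilde v}g_iu_{-v}$ are both of size $O(\delta_0)$, and both map $x_{i+1}$ to $\tilde x_{i+1}$. So they are equal, and $i,i+1$ are linked. Thus (a) holds if we keep in $E$ only those $j$ for which these conditions hold for all $|i-j|\le n_0$. If the conditions fail on a set of upper density at most $1/(100n_0)$, this removes a set of upper density at most $0.03$.
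\end{Remark}

\subsection{Proof of the Main Lemma in the unipotent case}
Let $X$ be a Kakutani factor of $S'$, and let $\pi,\rho$ be as in Lemma~\ref{lem:red}. Replacing $\pi$ by $u_t\pi$ for a typical $t$, we may assume that for a.e.\ point of $Y'$ its image is Diophantine beyond some $r_0$ and has trivial stabilizer in $N$. Put
\[
x(z)=\pi(y'(z)),\qquad \xi(z,j)=\rho\big(y'(z),s'_{h(z,j)}(z)\big).
\]
Then $x(T^jz)=u_{\xi(z,j)}x(z)$, and $\xi(z,1)$ is bounded.

Take $\epsilon,\delta$ from Lemma~\ref{lem:match} with $\alpha=1/2$ and $K=\{e\}$. Almost surely, both the range and the maximal local time of simple random walk up to time $n$ are $n^{1/2+o(1)}$ \cite{Re}. So we can choose $n_0$ such that the following holds on a set $\cK_0$ of measure greater than $0.99$. The point $x(z)$ is Diophantine beyond $n_0^{1/2}$. For $n\ge n_0$, the numbers $\xi(z,j)$ with $|j|\le n$ are bounded by $n^{1/2+\epsilon}$, and at most $n^{1/2+\epsilon}$ of them lie in any unit interval.

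Let $z_1,z_2$ be typical points that share their future, and put $x_j=x(T^jz_1)$ and $\tilde x_j=x(T^jz_2)$. Apply Lemma~\ref{lem:share} to the map $z\mapsto(x(z),\xi(z,1))$. It shows that, for a large enough $X_0$, the conditions in Remark~\ref{rem:link} fail on a set of upper density at most $1/(100n_0)$. Let $E$ be the set of $j$ kept in that remark for which $T^jz_1,T^jz_2\in\cK_0$. Its lower density is at least $0.95$, so Lemma~\ref{lem:match} gives $x(z_2)\in Nx(z_1)$. The same holds for typical points that share their past.

Two independent points in the fibre over $y$ are joined by a third typical point, which has the past of one and the future of the other. So by Fubini's theorem $x(z)=n(z)\chi(y)$ a.e., for a measurable $\chi:Y\to X$ and a unique measurable $n(z)\in N$. Since $x(Rz)\in Ux(z)$, the coset $Un(z)$ is $R$-invariant. It therefore depends only on $y$. Absorbing it into $\chi$, we get $x(z)=u_{\beta(z)}\chi(y)$ for a measurable real function $\beta$. Hence
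\[
\rho\big(y'(z),a_k(z)\big)=\beta(R^kz)-\beta(z),
\]
and so $|a_k(z)|\le M|\beta(R^kz)-\beta(z)|$. Any set of positive measure on which $\beta$ is bounded can serve as $\cK$. \qed

\section{Monotonicity of the scenery map}\label{sec:mono}

Let $\psi,b,F$ be as in Proposition~\ref{prop:psi}. So far $\psi$ is only an orbit map, which by itself carries no information. We now use that both sides of \eqref{eq:walks} involve random walks. The first point is that conditioning on $y$ cannot bias the image walk by an unbounded factor.

\begin{Lemma}\label{lem:dom}
For a.e.\ $y$ and every $j\in\Z$ there is $C(y,j)<\infty$ such that, for every cylinder set $\mathcal B\subset\{\pm1\}^\Z$,
\[
P\big(\omega'(z)\in\mathcal B,\ b(z)=j\mid y\big)\le C(y,j)\,P'(\omega'\in\mathcal B).
\]
\end{Lemma}

\begin{proof}
Let $\ell_t$ be the number of $i\in[0,t)$ with $s_i(z)=0$. Let $N_t$ be the number of these $i$ for which $\omega'(T^iz)\in\mathcal B$ and $b(T^iz)=j$. Since $R$ is ergodic on fibres, $N_t/\ell_t$ tends to the left hand side.

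By \eqref{eq:walks}, for each $i$ counted in $N_t$ the image walk is at the site $v=j-b(z)$ at time $h(z,i)\le Mt$. Each value of $h(z,i)$ occurs at most $M$ times. Let $\ell'_{Mt}(v)$ be the number of visits of the image walk to $v$ during $[0,Mt]$. The event $\mathcal B$ has its correct frequency among these visits, so
\[
N_t\le M\big(P'(\omega'\in\mathcal B)+o(1)\big)\,\ell'_{Mt}(v).
\]
For each fixed $v$, the families of random variables $\ell'_{Mt}(v)/\sqrt t$ and $\sqrt t/\ell_t$ are tight. By Fatou's lemma, $\liminf\ell'_{Mt}(v)/\ell_t$ is almost surely finite. Take for $C(y,j)$ the value of this lower limit at a typical point over $y$, multiplied by $M$.
\end{proof}

\begin{Lemma}\label{lem:lip}
There are a set $A\subset Y$ of positive measure and a constant $L$ such that $|F(y,v)|\le L|v|$ whenever $y\in A$ and $S^vy\in A$.
\end{Lemma}

\begin{proof}
For $r\ge1$, let $t$ be uniformly distributed in $[0,4r^2)\cap\Z$ and independent of $z$. By the local limit theorem there is $c\in(0,1)$, independent of $r$, such that $P(s_t=v)\ge c/r$ for $|v|\le r$. Put $\delta=c/10$.

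Let $Z_B$ be the set of $z$ such that, for every $n\ge1$, we have $|b(T^iz)|>B$ for at most $\delta n$ of the $i\in[0,n)$. In particular $|b|\le B$ on $Z_B$. By the maximal inequality, $P(Z_B)\to1$ as $B\to\infty$. So for suitable $B$ and $C_0$, the set
\[
A=\Big\{y:\ P(Z_B\mid y)\ge1-\delta,\ \ \sum_{|j|\le B}C(y,j)\le C_0\Big\}
\]
has positive measure. Let $y\in A$. By \eqref{eq:walks}, Lemma~\ref{lem:dom} and Kolmogorov's inequality,
\begin{align*}
P\big(|F(y,s_t)|>L_0r+2B\mid y\big)
&\le2\delta+C_0\,P'\Big(\max_{0\le i\le4Mr^2}|s'_i|>L_0r\Big)\\
&\le2\delta+4MC_0L_0^{-2}.
\end{align*}
Choose $L_0$ so that this is at most $3\delta$. Since $s_t$ is independent of $y$, we get $|F(y,v)|\le L_0r+2B$ for all but $0.3r$ of the integers $v\in[-r,r]$.

If also $S^ry\in A$, then some $v\in[0,r]$ satisfies this bound both for $F(y,v)$ and for $F(S^ry,v-r)$. The difference of these two numbers is $F(y,r)$. So we may take $L=2L_0+4B$.
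\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Psi$ be given by Lemma~\ref{lem:red}. By Lemma~\ref{lem:lip}, the cocycle that $F$ induces on $A$ is integrable. So there is a constant $\kappa$ such that $F(y,v)/v\to\kappa$ as $|v|\to\infty$ along the visits to $A$, for a.e.\ $y$. The contribution of the stretch between $v$ and the last visit to $A$ before it is stationary in $v$. Hence $F(y,v)/v\to\kappa$ in probability along all $v$. Now \eqref{eq:walks} gives
\[
\frac{s'_{h(z,t)}(z)-\kappa\,s_t(z)}{\sqrt t}\longrightarrow0\qquad\text{in probability.}
\]
The central limit theorem for $s'$ holds under every probability measure absolutely continuous with respect to $P'$ \cite{Ea}, and $h(z,t)/t\to\bar h$. So $s'_{h(z,t)}/\sqrt t$ is asymptotically normal with variance $\bar h$. Therefore
\begin{equation}\label{eq:kappa}
\kappa^2=\bar h>0 .
\end{equation}
Replacing $S'$ by its inverse if necessary, we assume that $\kappa>0$.

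Let $A_0$ be the set of $y\in A$ such that $F(y,v)>0$ for all $v>0$ with $S^vy\in A$. Along the forward visits of a typical orbit to $A$, the cocycle tends to $+\infty$, so it attains its minimum for a last time. Hence $\nu(A_0)>0$. The cocycle induced by $F$ on $A_0$ is generated by a function $F_0\ge1$, and $\int_{A_0}F_0\,d\nu=\kappa$ by the ergodic theorem.

Let $\hat S$ be the tower of height $F_0$ over the induced map $S_{A_0}$. It is Kakutani equivalent to $S$. The common base has measure $\nu(A_0)$ for $S$ and $\nu(A_0)/\kappa$ for $\hat S$, so the equivalence is even if $\kappa=1$. The map
\[
\hat\psi(y,i)=S'^{\,i}\psi(y)\qquad(y\in A_0,\ 0\le i<F_0(y))
\]
intertwines $\hat S$ with $S'$. It is nonsingular, because $\Psi$ is. By ergodicity it is therefore measure preserving. This proves \ref{A1}. A factor map has speed $1$, so in that case $\kappa=1$ and $\ent(S')\le\ent(\hat S)=\ent(S)$. This proves \ref{A3}.

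Suppose now that $T_S$ and $T_{S'}$ are Kakutani equivalent. By \ref{A1}, $S$ also satisfies the hypothesis imposed on $S'$. So Proposition~\ref{prop:psi} applies to the monotone map in the opposite direction, and gives an orbit map $\psi':Y'\to Y$. The two monotone maps are mutually inverse on orbits, so $\psi'(\psi(y))$ lies in the orbit of $y$ for a.e.\ $y$. Thus $\hat\psi$ takes distinct orbits to distinct orbits. It is injective on each orbit, since $S'$ is aperiodic. So $\hat\psi$ is an isomorphism. Together with \eqref{eq:kappa} this proves \ref{A2}.
\end{proof}

\section{From time-one maps to flows}\label{sec:timeone}

The rigidity theorem of \cite{LW1} concerns flows, while Theorem~\ref{thm:main} gives an equivalence of time-one maps. The next proposition connects the two. Its first two steps follow the study of the normalizer in \cite{LW2}.

\begin{Proposition}\label{prop:timeone}
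In the setting of Theorem~\ref{thm:unip}, if $S_1$ and $S_2$ are Kakutani equivalent, then so are the two unipotent flows.
\end{Proposition}

\begin{proof}
We write $u_t$ for both flows, and use the notation of \S\ref{sec:unip} for $G_2/\Gamma_2$. Let $\psi$ be a monotone map from $S_1$ to $S_2$ that comes from the equivalence, and let $F$ be its cocycle. Recall that $S_1$ is mixing, by Moore's theorem.

\smallskip
\emph{Step 1: the flow direction.} Apply Lemma~\ref{lem:match} with $\alpha=1$ and $K=\{e\}$ to
\[
x_j=\psi(S_1^jy),\qquad \tilde x_j=\psi(S_1^ju_ry).
\]
Condition (b) follows from \eqref{eq:mono}. If $n_0$ is large, (c) holds for a set of $j$ of density at least $0.99$. As $r\to0$, the pair $(\psi(u_ry),F(u_ry,1))$ converges in measure to $(\psi(y),F(y,1))$. So for small $r$ and a.e.\ $y$, Remark~\ref{rem:link} and the ergodic theorem provide the set $E$. It follows that $\psi(u_ry)=\beta(y,r)\psi(y)$ a.e., with $\beta(y,r)\in N$, for small $r$ and hence for all $r$.

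The function $\beta$ is a cocycle and $\beta(y,1)\in U$. Expanding $\beta(y,r+1)$ in two ways shows that the image of $\beta(y,r)$ in $N/U$ is $S_1$-invariant. So this image is a constant, and as a function of $r$ it is a one-parameter subgroup that is trivial at $r=1$. A lift of this subgroup to $N$ centralizes $U$, since its time-one element does. Correcting the lift by elements of $U$, we obtain a one-parameter group $k_r$ commuting with $U$, with $k_1=e$, such that
\[
\psi(u_ry)=k_r\,u_{F(y,r)}\,\psi(y).
\]
Here $F$ has been extended to a real valued cocycle over the flow.

For large $B$, let $A$ be the set of typical $y$ such that $|F(y,r)|\le B$ for all $r\in[-1,1]$ outside a set of length $1/4$. Its measure exceeds $0.99$. Suppose that $y,u_vy\in A$ with $v>0$. Choose a typical $r\in[0,1]$ such that $F(y,r)$ and $F(u_vy,r+\lfloor v\rfloor-v)$ are both at most $B$ in absolute value. Then $F(y,v)$ differs from $F(u_ry,\lfloor v\rfloor)$ by at most $2B$. So there is a constant $C$ with
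\begin{equation}\label{eq:coarse}
v/M-C\le F(y,v)\le Mv+C\qquad(y,u_vy\in A,\ v>0).
\end{equation}

\smallskip
\emph{Step 2: the compact group $K=\{k_r\}$ is trivial.} The centralizer of $K$ is reductive and contains $U$, so we may choose $H$ to commute with $K$. Let $\lambda$ be an irrational number close to $1$. Let $d\in G_1$ be close to the identity, with $du_td^{-1}=u_{\lambda t}$. Put
\[
x_j=\psi(S_1^jy),\qquad \tilde x_j=k_{-\lambda j}\,\psi(dS_1^jy)=u_{F(dy,\lambda j)}\,\psi(dy).
\]
As $\lambda\to1$ we have $k_\lambda\to e$. Also $(\psi(dy),F(dy,\lambda))$ converges in measure to $(\psi(y),F(y,1))$, because measurable cocycles are continuous in measure. So for most $j$ we have $\psi(dS_1^jy)=g_j^0x_j$ with $g_j^0$ small, and we put $g_j=k_{-\lambda j}g_j^0\in B_\delta K$. The argument of Remark~\ref{rem:link}, applied to $g^0_{i+1}$ and $k_\lambda u_{\tilde v}g_i^0u_{-v}$, gives condition (a). Condition (b) follows from \eqref{eq:coarse} if we keep only those $j$ with $dS_1^jy\in A$. By Lemma~\ref{lem:match}, $\psi(dy)=n(y)\psi(y)$ a.e., with $n(y)\in N$.

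Now compute $\psi(du_1y)=\psi(u_\lambda dy)$ in two ways. This gives $n(S_1y)=k_\lambda n(y)$ in $N/U$. Since $S_1$ is mixing, it has no nontrivial rotation factor. So $k_\lambda\in U$, and therefore $k_\lambda=e$. As $k_1=e$ and $\lambda$ is irrational, $K$ is trivial.

\smallskip
\emph{Step 3: the equivalence.} We now have $\psi(u_vy)=u_{F(y,v)}\psi(y)$ for typical points. Choose a cross-section $\Sigma\subset A$ of the first flow whose return times exceed $M(C+1)$. By \eqref{eq:coarse}, the value of $F$ at the first return is at least $1$ and is integrable on $\Sigma$. The special flow over the return map under this function is Kakutani equivalent to the first flow. As in \S\ref{sec:mono}, the map $(y,t)\mapsto u_t\psi(y)$ is a factor map from this special flow onto the second flow.

Aperiodic factors of loosely Kronecker flows are loosely Kronecker \cite{ORW}. So the first flow is not loosely Kronecker, and Steps 1 and 2 apply to the monotone map in the opposite direction as well. Hence $\psi$ takes distinct flow orbits to distinct flow orbits, and the factor map is an isomorphism.
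\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unip}]
If \ref{B3} holds, then $S_1$ is isomorphic to $S_2$ or to $S_2^{-1}$, which gives \ref{B2}. Clearly \ref{B2} implies \ref{B1}. Assume \ref{B1}. The suspension of $S_2$ factors onto the second unipotent flow, so Theorem~\ref{thm:main} applies and shows that $S_1$ is Kakutani equivalent to $S_2^{\pm1}$. By Proposition~\ref{prop:timeone}, the flows $u^{(1)}_t$ and $u^{(2)}_{\pm t}$ are Kakutani equivalent. The theorem of Lindenstrauss and Wei quoted in the introduction now gives \ref{B3}.
\end{proof}

\end{document}
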